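\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\newcommand{\ind}{\mathop{\mathpalette\Ind{}}\nolimits}
\newcommand{\NTP}{\ensuremath{\mathrm{NTP}_2}}
\newcommand{\TP}{\ensuremath{\mathrm{TP}_2}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
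\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Sk}{Sk}

\begin{document}

\title{Uniform local character over finite sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a theory is \NTP{} if and only if dividing has uniform local character over finite sets: every finite consistent set of instances of a formula has a subset of bounded size over which none of the instances $k$-divides. We deduce that \NTP{} is also characterized by a polynomial bound on the number of pairwise inconsistent partial types over a finite set. These are the \NTP{} counterparts of uniform definability of types over finite sets and of the Sauer--Shelah lemma, and they address conjectures of Chernikov and Jiang. The main tool is strict independence, applied to limit types of indiscernible sequences.
\end{abstract}
\maketitle

\section{Introduction}

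\subsection{Background}

A theory is stable when all types are definable. In a dependent theory this fails, but a trace of it survives: by a theorem of Chernikov and Simon \cite{CS}, types over \emph{finite} sets are uniformly definable. Similarly, a theory is simple when dividing has local character. Since \NTP{} stands to simplicity as dependence stands to stability, one expects local character to survive in \NTP{} theories over finite sets, with uniform bounds.

Chernikov and Jiang \cite{CJ} recently made several finitary conjectures about forking in \NTP{} theories. They consider uniform local character over finite sets (ULCFS, see \cite[Section 9]{CJ}) and, following a question of Adler, functions that count partial types. For simple theories, uniform local character comes from the finiteness of the local ranks. For dependent theories, polynomial bounds on the number of types come from the Sauer--Shelah lemma. Neither argument is available in \NTP{}, and as far as we know neither conclusion was known for \NTP{} theories, or even for all resilient theories.

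We prove both. The formulations are our own (Definitions \ref{def:ulcfs} and \ref{def:count}) and may differ in detail from those of \cite{CJ}. We allow the sequences witnessing dividing to lie anywhere in the monster model, and we exclude even a fixed finite approximation to dividing. No result of \cite{CJ} is used.

Our method comes from the work of Kaplan and Usvyatsov on strict independence \cite{KU}. They call a sequence a \emph{witness} if it witnesses every instance of dividing. They show that in resilient theories witnesses are recognized by the condition $a_{\neq i}\ind a_i$, and that a witness can be used in reverse, to test whether a type is strict \cite[Theorem 5.2 and Lemma 4.5]{KU}. We apply this test to limit types of an indiscernible sequence, over sets which need not be extension bases.

\subsection{Overview}

Our main result is the following.

\begin{thm}\label{thm:intro}
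The following are equivalent for a complete theory $T$.
\begin{enumerate}
\item $T$ is \NTP{}.
\item For every $\varphi(x,y)$ and $k$ there is $d$ such that, whenever $B$ is finite and $\{\varphi(x,b)\mid b\in B\}$ is consistent, there is $B_0\subseteq B$ of size at most $d$ over which no $\varphi(x,b)$ with $b\in B$ $k$-divides.
\item $T$ has ULCFS: (2) holds with $k$-dividing replaced by a first order approximation depending only on $\varphi$ and $k$.
\item For every $\varphi(x,y)$ and $m$ there is $d$ such that, for every $r$, a family of pairwise $m$-inconsistent positive $\varphi$-types of size at most $r$ over a set of $l$ parameters has $O(l^d)$ members.
\end{enumerate}
\end{thm}

In (2) and (3), consistency can be weakened to a $(p,q)$-property, Theorem \ref{thm:main}. As a further consequence, types over pseudofinite sets in \NTP{} theories have local character in the usual sense, Corollary \ref{cor:pseudo}.

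The main lemma, Lemma \ref{lem:main}, says that under a resilience hypothesis a formula which divides over a dense part of an indiscernible sequence is satisfied by only finitely many of the other members. Kaplan and Simon proved such a statement for $\omega$-resilient \NTP{} theories \cite[Theorem 4.4]{KS}. We need it for Skolem hulls as well, and we derive both versions from strict independence.

Section \ref{sec:witness} removes the resilience hypothesis. This step cannot be avoided, since (2) immediately implies resilience, which was left open for \NTP{} theories in \cite[Question 4.14]{BYC}. It is not sufficient by itself: resilience concerns indiscernible sequences, whereas (2) concerns arbitrary finite sets.

Section \ref{sec:ulc} passes from sequences to finite sets. Resilience and the minimax theorem give a random small subset of $B$ which is good for each $b\in B$ with probability bounded away from zero. This use of linear programming duality goes back to \cite{AK}, and it underlies \cite{CS} and \cite{MY}. In those last two papers finite VC-dimension is then used to replace the random subset by a bounded one. We have no such bound. Instead, the main lemma supplies a selection lemma, which lets us run the greedy construction of weak $\varepsilon$-nets from \cite{ABFK}.

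Section \ref{sec:quant} contains the counting theorem, and Section \ref{sec:problems} some open problems.

\section{Preliminaries}

\subsection{Notations}

We fix a complete $L$-theory $T$ with monster model $\C$. We write $a\ind^d_A B$ if $\tp(a/AB)$ does not divide over $A$. If $B$ is a set of tuples, then $\varphi(x,B)=\{\varphi(x,b)\mid b\in B\}$. When $B$ serves as a base, it stands for the set of entries of its tuples. For a sequence $a=(a_i)$ and a set of indices $F$ we put $a_F=(a_i)_{i\in F}$.

A formula $\varphi(x,b)$ \emph{$k$-divides} over $A$ if there is an infinite sequence $(b_j)$ of realizations of $\tp(b/A)$ such that $\{\varphi(x,b_j)\}_j$ is $k$-inconsistent. The sequence can be taken $A$-indiscernible and starting with $b$. A \emph{Morley sequence} of a global invariant type $p$ over $B$ is a sequence with $a_s\models p|_{Ba_{<s}}$ for all $s$.

We also fix a Skolem expansion of $\C$ to a language $L^*$, which we may assume to be a monster model as well. The Skolem hull $\Sk(A)$ is an elementary substructure of $\C$. Types, formulas and indiscernibility refer to $L$ unless another language is named. Dividing always refers to $L$, and no tameness is assumed of the expansion.

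\subsection{Dividing and \NTP{}}

\begin{fact}\label{fac:div}
(See \cite[Fact 2.1 and Claim 2.2]{KU} for (2).)
\begin{enumerate}
\item If $\tp(D/Ab)$ is finitely satisfiable in $A$, then $D\ind^d_A b$.
\item Suppose that $D\ind^d_A b$ and that $I$ is an $A$-indiscernible sequence starting with $b$. Then some $I'\equiv_{Ab}I$ is $AD$-indiscernible. In particular, if $\varphi(x,b)$ divides over $A$, then it divides over $AD$.
\end{enumerate}
\end{fact}

A formula $\varphi(x,y)$ has \TP{} if for some $k$ there is an array $(b_{i,j})_{i,j<\omega}$ such that each row $\{\varphi(x,b_{i,j})\}_j$ is $k$-inconsistent and each path $\{\varphi(x,b_{i,f(i)})\}_i$ is consistent. By compactness, arbitrarily large finite arrays with the same $k$ suffice. By Ramsey's theorem, the rows may be taken mutually indiscernible and the sequence of rows indiscernible. The theory $T$ is \NTP{} if no formula has \TP{}.

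\begin{obs}\label{obs:colour}
Fix $\varphi(x,y)$ and $k$. Suppose that for all $n,N<\omega$ there are $a_0,\dots,a_{N-1}$ with the following property: for each $\chi\colon N\to n$ there are $b_0,\dots,b_{n-1}$ such that $\{\varphi(x,b_s)\}_{s<n}$ is $k$-inconsistent and $\varphi(a_l,b_{\chi(l)})$ holds for all $l<N$. Then $\varphi$ has \TP{}.
\end{obs}

\begin{proof}
Given $K$ and $n$, take $N=n^K$ and index the $a$'s by the functions $f\colon K\to n$. The colouring $f\mapsto f(i)$ provides the $i$-th row of a $K\times n$ array, and $a_f$ realizes the path $f$.
\end{proof}

\subsection{Strict independence}

\begin{defn}
A global $A$-invariant type $p$ is \emph{strictly invariant} over $A$ if $B\ind^d_A c$ whenever $B\supseteq A$ and $c\models p|_B$.

A family $(o_s)$ of tuples is \emph{strictly independent} over $A$ if, given $A$-indiscernible sequences $I_s$ starting with $o_s$, there are $I'_s\equiv_{Ao_s}I_s$ which are mutually indiscernible over $A$.
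\end{defn}

In this subsection the tuples $o_s$ and the variables of the types may be infinite.

\begin{fact}\label{fac:strict}
\begin{enumerate}
\item (Shelah \cite{Sh783}; see \cite[Lemma 3.11]{KU}.) In any theory and for any set $A$, a Morley sequence over $A$ of a type strictly invariant over $A$ is strictly independent over $A$.
\item (Chernikov and Kaplan \cite{CK}; see \cite[Fact 3.13]{KU}.) If $T$ is \NTP{} and $M$ is a model, then every type over $M$ has a global extension which is strictly invariant over $M$.
\end{enumerate}
\end{fact}

We use Kim's lemma for \NTP{} theories \cite[Lemma 3.12]{KU} in the following form.

\begin{lem}\label{lem:kim}
($T$ \NTP{}) For every $\varphi(x,y)$ and $k$ there is $n_0$ such that the following holds. Let $(o_s)_{s<n}$ be strictly independent over $A$, and suppose that each $\varphi(x,b_s)$, $s<n$, $k$-divides over $A$. Then there are $b'_s$ such that $b'_so_s\equiv_A b_so_s$ and $\{\varphi(x,b'_s)\}_{s<n}$ is $n_0$-inconsistent.
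\end{lem}

\begin{proof}
Choose $n_0$ such that no $n_0\times\omega$ array for $\varphi$ has $k$-inconsistent rows and consistent paths. For each $s$ take an $A$-indiscernible sequence $(b_{s,j}o_{s,j})_{j<\omega}$ starting with $b_so_s$ such that $\{\varphi(x,b_{s,j})\}_j$ is $k$-inconsistent. After moving the $s$-th sequence by an automorphism over $Ao_s$, we may assume that the sequences $(o_{s,j})_j$ are mutually indiscernible over $A$.

By Ramsey's theorem and compactness, extract from the sequences of pairs mutually $A$-indiscernible ones. This changes neither the type over $A$ of any single sequence nor the joint type over $A$ of the sequences $(o_{s,j})_j$. After an automorphism over $A$ we thus have $o_{s,0}=o_s$ again. Put $b'_s=b_{s,0}$. If $n_0$ of the formulas $\varphi(x,b'_s)$ were jointly consistent, then by mutual indiscernibility so would be every path through the corresponding rows.
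\end{proof}

Note that if $b_s$ is a subtuple of $o_s$, then $b'_s=b_s$.

\section{Basic notions}

\begin{defn}
Let $\Delta$ be a finite set of formulas $\delta(y,z)$ and let $N<\omega$. We say that $\varphi(x,b)$ \emph{$(k,\Delta,N)$-divides} over $C$ if there are $b_0,\dots,b_{N-1}$, each with the same $\Delta$-type over $C$ as $b$, such that $\{\varphi(x,b_j)\}_{j<N}$ is $k$-inconsistent.
\end{defn}

This property passes from $C$ to its subsets. When $C$ is enumerated by a tuple $c$ of fixed finite length, it is a first order property of $(b,c)$. By compactness, $\varphi(x,b)$ $k$-divides over $C$ if and only if it $(k,\Delta,N)$-divides over every finite subset of $C$, for all $\Delta$ and $N$. In particular $k$-dividing is type-definable.

\begin{defn}\label{def:ulcfs}
$T$ has \emph{uniform local character over finite sets} (ULCFS) if for every $\varphi(x,y)$ and $k$ there are $d$, $\Delta$ and $N$ such that the following holds. Whenever $B$ is a finite set of $y$-tuples and $\varphi(x,B)$ is consistent, there is $B_0\subseteq B$ with $|B_0|\le d$ such that no $\varphi(x,b)$ with $b\in B$ $(k,\Delta,N)$-divides over $B_0$.
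\end{defn}

\begin{example}
Let $\varphi(x;y,y')$ be $y<x<y'$ in a dense linear order. Given finitely many intervals with a common point, take one with the largest left endpoint and one with the smallest right endpoint. No interval of the family divides over these two. On the other hand, in an infinite sequence of intervals shrinking at both ends, each interval $2$-divides over its predecessors. So the finiteness of $B$ is essential.
\end{example}

\begin{defn}\label{def:count}
Two sets $S,S'$ of $y$-tuples are \emph{$m$-inconsistent} (for $\varphi$) if $\varphi(x,S_0\cup S'_0)$ is inconsistent for some $S_0\subseteq S$ and $S'_0\subseteq S'$ of size at most $m$.

Let $f_\varphi(m,r,l)$ be the largest size of a family of pairwise $m$-inconsistent subsets $S$ of a set of $l$ tuples, such that each $S$ has size at most $r$ and each $\varphi(x,S)$ is consistent.
\end{defn}

Trivially $f_\varphi(m,r,l)=O(l^r)$. The question is whether the exponent can be made independent of $r$. The implied constant cannot be: in the random graph, the formula $R(x,y)\wedge\neg R(x,y')$ has $f_\varphi(1,r,2r)\ge 2^r$.

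The last definition lets us treat sets and Skolem hulls together.

\begin{defn}
Let $L'$ be $L$ or $L^*$. Put $\langle A\rangle=A$ in the first case and $\langle A\rangle=\Sk(A)$ in the second. We call $T$ \emph{$L'$-resilient} if, whenever $(a_i)_{i\in\Z}$ is $L'$-indiscernible and an $L$-formula $\varphi(x,a_0)$ divides over $\langle a_{\neq0}\rangle$, the set $\{\varphi(x,a_i)\}_{i\in\Z}$ is inconsistent.
\end{defn}

Thus $L$-resilience is resilience in the sense of \cite{BYC}, and $L^*$-resilience is a formally weaker property.

\section{The main lemma}

In this section $L'$ is $L$ or $L^*$, $(a_i)_{i\in\R}$ is an $L'$-indiscernible sequence of finite tuples, and $A=\langle a_\Q\rangle$. We first use a witness to test strictness, in the manner of \cite[Observation 4.4 and Lemma 4.5]{KU}.

\begin{lem}\label{lem:limit}
($T$ $L'$-resilient) Let $c_0<\dots<c_{N-1}$ be irrational, and let $o=(a_{c_l})_{l<N}$. Then there are tuples $o^s=(o^s_l)_{l<N}$ for $s<\omega$, each realizing $\tp(o/A)$, such that:
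\begin{enumerate}
\item $(o^s)_{s<\omega}$ is strictly independent over $A$;
\item $(o_l^{\chi(l)})_{l<N}\equiv o$ for every $\chi\colon N\to\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Take an ultrafilter on $\Q^N$ containing, for each $\varepsilon>0$, the set of $\bar q$ with $c_l-\varepsilon<q_l<c_l$ for all $l$. Let $p'$ be the limit along it of the global $L'$-types of $(a_{q_l})_{l<N}$, and let $p$ be the restriction of $p'$ to $L$. Both are finitely satisfiable in $A$, hence $A$-invariant, and $p$ extends $\tp(o/A)$.

Let $(o^s)$ be any Morley sequence of $p'$ over $A$. For each $l$, insert the tuples $o^s_l$ into the cut $c_l$ of $a_\Q$, in decreasing order of $s$. Then:
\begin{itemize}
\item[$(*)$] the enlarged sequence is $L'$-indiscernible.
\end{itemize}
This follows by induction on the number of indices $s$ occurring in a formula. The last $o^s$ may be replaced by $(a_{q_l})_{l<N}$ for almost all $\bar q$, and for $\bar q$ close to $\bar c$ this preserves the order type. In particular (2) holds. By Fact \ref{fac:strict}(1), it remains to show that $p$ is strictly invariant over $A$.

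Suppose not. Then there are $B\supseteq A$, tuples $b\in B$ and $e\in A$, and a formula $\psi(b,z,e)\in p$ such that $\psi(x,o,e)$ divides over $A$. Let $(o^s)_{s\in\Z}$ be a Morley sequence of $p'$ over $B$. Then $b$ realizes $\{\psi(x,o^s,e)\}_{s\in\Z}$.

The type of $D=\langle Ao^{\neq0}\rangle$ over $Ao^0$ is finitely satisfiable in $A$. Indeed, by $(*)$, in any $L'$-formula the tuples $o^s_l$ with $s\neq0$ can be replaced by members of $a_\Q$ lying close to $c_l$ on the appropriate side. By Fact \ref{fac:div}, $\psi(x,o^0,e)$ divides over $D$. So the $L'$-indiscernible sequence $(o^se)_{s\in\Z}$ contradicts $L'$-resilience.
\end{proof}

\begin{lem}[The main lemma]\label{lem:main}
($T$ \NTP{} and $L'$-resilient) If $\varphi(x,b)$ divides over $A$, then $\varphi(a_c,b)$ holds for only finitely many irrational $c$.
\end{lem}

\begin{proof}
Suppose that $\varphi(x,b)$ $k$-divides over $A$ and that $\varphi(a_c,b)$ holds for infinitely many irrational $c$. Let $n_0$ be given by Lemma \ref{lem:kim}. Fix $n$ and $N$, choose such irrationals $c_0<\dots<c_{N-1}$, and take $o$ and $(o^s)$ as in Lemma \ref{lem:limit}.

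For $s<n$ choose $b_s$ with $b_so^s\equiv_A bo$. By Lemma \ref{lem:kim} we may assume that $\{\varphi(x,b_s)\}_{s<n}$ is $n_0$-inconsistent. We have $\varphi(o^s_l,b_s)$ for all $s<n$ and $l<N$.

Given $\chi\colon N\to n$, apply an automorphism of $\C$ taking $(o_l^{\chi(l)})_{l<N}$ to $o$. The images $b'_s$ of the $b_s$ give an $n_0$-inconsistent family, and $\varphi(a_{c_l},b'_{\chi(l)})$ holds for all $l$. By Observation \ref{obs:colour}, $\varphi$ has \TP{}, a contradiction.
\end{proof}

\section{On indiscernible sequences and witnesses}\label{sec:witness}

We now show that \NTP{} alone suffices for the main lemma. We begin with Skolem hulls, where strictly invariant types are available. The condition $a_{\neq i}\ind a_i$ of \cite{KU} allows us to replace any set of members of a sequence by a strictly independent copy while keeping the other members fixed. Doing so repeatedly produces \TP{} in the parameter variable. The formula we obtain says that a set contains one point and misses another set; formulas of this shape are familiar from the study of $\mathrm{SOP}_3$, see e.g.\ \cite{Che26}.

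\begin{prop}\label{prop:skolem}
If $T$ is \NTP{}, then it is $L^*$-resilient.
\end{prop}

\begin{proof}
Suppose not, and stretch a counterexample to an $L^*$-indiscernible sequence $(a_i)_{i\in\R}$. Put $M=\Sk(a_\Q)$. Then $\{\varphi(x,a_i)\}_{i\in\R}$ is consistent, and for some $k$ the formula $\varphi(x,a_c)$ $k$-divides over $M$ for every irrational $c$.

Choose irrationals $c_0<c_1<\cdots$ and put $e=(a_{c_i})_{i<\omega}$. Replacing irrational indices by nearby rational ones shows that $\tp(e_{\omega\setminus H}/Me_H)$ is finitely satisfiable in $M$. Hence
\begin{equation}\label{eq:indep}
e_{\omega\setminus H}\ind^d_M e_H\qquad\text{for every }H\subseteq\omega.
\end{equation}
For an $\omega$-tuple $g$ and a finite $F\subseteq\omega$, write $\Phi(x,g_F)$ for $\bigwedge_{i\in F}\varphi(x,g_i)$. By Fact \ref{fac:strict}(2), let $p$ be a global extension of $\tp(e/M)$ which is strictly invariant over $M$. Let $(e^s)_{s<\omega}$ be a Morley sequence of $p$ over $M$.

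\medskip\noindent\emph{Step 1: choosing $j$ and $n$.}
For $j\ge0$ and $n\ge1$, colour the sequences $F_0<\dots<F_j$ of $n$-element subsets of $\omega$ according to whether $\bigwedge_{s\le j}\Phi(x,e^s_{F_s})$ is consistent. By Ramsey's theorem and diagonalization, there is an infinite $X\subseteq\omega$ such that each of these colourings is constant on a tail of $X$. Call $(j,n)$ \emph{positive} if the constant value is ``consistent''.

Every pair $(0,n)$ is positive. By Fact \ref{fac:strict}(1) and Lemma \ref{lem:kim}, $(n_0-1,1)$ is not. So we can fix $j$ and $n$ such that $(j,n')$ is positive for all $n'$, while $(j+1,n)$ is not positive.

\medskip\noindent\emph{Step 2: choosing blocks.}
Fix $K,\ell\ge1$. We will build a $K\times\ell$ array for a formula depending only on $\varphi$, $j$ and $n$. Put $n'=(\ell^K+\ell)n$. In a sufficiently far tail of $X$, choose pairwise disjoint $n$-element sets
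\[
Y_f\quad(f\colon K\to\ell),\qquad W_t\quad(t<\ell),
\]
with every $Y_f$ below every $W_t$. Their union $F$ has size $n'$. Choose sets $F<S'_2<\dots<S'_{j+1}$ of size $n'$ in $X$, and $n$-element subsets $S_s\subseteq S'_s$.

For $u=(u^2,\dots,u^{j+1})$ put $\sigma(x,u)=\bigwedge_{s=2}^{j+1}\Phi(x,u^s_{S_s})$, an empty conjunction if $j=0$. Write $e^*=(e^2,\dots,e^{j+1})$. By Step 1 and the indiscernibility of $(e^s)$,
\begin{align}
&\Phi(x,e^0_F)\wedge\sigma(x,e^*)\ \text{ is consistent,}\label{eq:cons}\\
&\Phi(x,e^0_{Y_f})\wedge\Phi(x,e^1_{W_t})\wedge\sigma(x,e^*)\ \text{ is inconsistent for all }f,t.\label{eq:incons}
\end{align}

\medskip\noindent\emph{Step 3: building one row.}
Fix $i<K$. The sets
\[
H_t=W_t\cup\bigcup\{Y_f\mid f(i)=t\}\qquad(t<\ell)
\]
are pairwise disjoint. We construct $g^0=e,g^1,\dots,g^\ell$, all realizing $\tp(e/M)$, such that $g^{t+1}$ agrees with $g^t$ outside $H_t$ and
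\[
g^t_{H_t}\,g^{t+1}_{H_t}\equiv_M e^0_{H_t}\,e^1_{H_t}.
\]
Given $g^t$, take an $M$-conjugate of the sequence $(e^s_{H_t})_{s<\omega}$ starting with $g^t_{H_t}$. By \eqref{eq:indep} and Fact \ref{fac:div}, it can be chosen indiscernible over $Mg^t_{\omega\setminus H_t}$. Let $g^{t+1}_{H_t}$ be its second member.

Now let $u=(u^2,\dots,u^{j+1})$ be a Morley sequence of $p$ over $Mg^0\dots g^\ell$. As $p$ is $M$-invariant,
\[
g^tu\equiv_M e^0e^*\qquad\text{and}\qquad g^t_{H_t}\,g^{t+1}_{H_t}\,u\equiv_M e^0_{H_t}\,e^1_{H_t}\,e^*.
\]
By \eqref{eq:cons}, choose $v_t$ realizing $\Phi(x,g^t_F)\wedge\sigma(x,u)$. Put $w_t=g^{t+1}_{W_t}$. Since the sets $H_t$ are disjoint, $g^{t'}_{W_t}=w_t$ for $t'>t$, and $g^t_{Y_f}=e_{Y_f}$ when $f(i)=t$.

Let $\bar y$ be an $n$-tuple of variables of the sort of $y$, and let $\theta_{i,t}(\bar y)$ be
\[
\Phi(v_t,\bar y)\ \wedge\ \neg\exists x\,\bigl(\Phi(x,\bar y)\wedge\Phi(x,w_t)\wedge\sigma(x,u)\bigr).
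\]
If $f(i)=t$, then $e_{Y_f}$ satisfies $\theta_{i,t}$, by the choice of $v_t$ and by \eqref{eq:incons}. If $t<t'$, then $\theta_{i,t}\wedge\theta_{i,t'}$ is inconsistent. Indeed, $v_{t'}$ satisfies $\Phi(x,w_t)\wedge\sigma(x,u)$, so $\Phi(v_{t'},\bar y)$ contradicts the second conjunct of $\theta_{i,t}$.

\medskip
Carry out Step 3 for each $i<K$, always starting from $e$. The rows $\{\theta_{i,t}\}_{t<\ell}$ are $2$-inconsistent, and $e_{Y_f}$ realizes the path $f$. All the $\theta_{i,t}$ are instances of one $L$-formula which does not depend on $K$ or $\ell$. This formula has \TP{}, a contradiction.
\end{proof}

To remove the Skolem hulls, we turn a counterexample to resilience into a counterexample to the main lemma for $L^*$. We exchange adjacent members of an indiscernible sequence one pair at a time, as in Shelah's proof that an unstable theory has the independence property or the strict order property \cite[II.4.7]{Sh}. Each exchange is justified by an array argument like those of \cite[Section 1]{BYC}.

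\begin{prop}\label{prop:res}
If $T$ is \NTP{}, then it is $L$-resilient.
\end{prop}

\begin{proof}
Suppose that $(a_i)_{i\in\Z}$ is indiscernible, $\{\varphi(x,a_i)\}_i$ is consistent, and $\varphi(x,a_0)$ $k$-divides over $a_{\neq0}$. Call $(b_i)_{i<n}$ a \emph{copy} if it has the same type as $(a_i)_{i<n}$. Subsequences of copies are copies. We will use the following remark.
\begin{itemize}
\item[$(\dagger)$] Given a copy, an index $i$ and a set $D$, we can change $b_i$ alone so that the result is a copy and $\varphi(x,b_i)$ $k$-divides over $D$.
\end{itemize}
To see this, take a sequence witnessing that $\varphi(x,b_i)$ $k$-divides over $b_{\neq i}$, extract from it one which is indiscernible over $Db_{\neq i}$, and use its first member.

For finite sequences $\bar u,\bar v$ of $x$-tuples, let $\pi(y;\bar u,\bar v)$ say that $\varphi(u,y)$ holds for all $u$ in $\bar u$ and that $\varphi(x,y)$ $k$-divides over $\Sk(\bar v)$. This is a set of $L$-formulas whose parameters are fixed Skolem terms in $\bar u\bar v$.

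\medskip\noindent\emph{Claim 1.} There is an $L^*$-indiscernible sequence $(d_q)_{q\in\R}$ with the following property. For all $n$ and all finite sets of reals $U_i<V_i$ ($i<n$), some copy $(b_i)_{i<n}$ has $b_i\models\pi(y;d_{U_i},d_{V_i})$ for all $i$.

\smallskip
First fix $\ell$, $n$ and a map $t\colon n\to\{0,\dots,\ell\}$. We find $d_1,\dots,d_\ell$ and a copy with $b_i\models\pi(y;d_{\le t(i)},d_{>t(i)})$ for all $i$. Start with any copy, and go through $q=\ell,\ell-1,\dots,0$. At stage $q$, apply $(\dagger)$ with $D=\Sk(d_{>q})$ to each $i$ with $t(i)=q$ in turn. Then, if $q\ge1$, let $d_q$ realize $\bigwedge_{i<n}\varphi(x,b_i)$ for the current copy. The tuple $b_i$ is changed only at stage $t(i)$, so this works.

By concatenating maps, we can choose one sequence $d_1,\dots,d_\ell$ which has a suitable copy for every $t$ with $n$ below a given bound. This property of $d_1,\dots,d_\ell$ is type-definable in $L^*$ and passes to subsequences. Ramsey's theorem and compactness now give Claim 1.

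\medskip
Let $w$ be a finite word in two letters $\alpha,\beta$, and let $\bar q$ be an increasing tuple of reals of the same length. Put $\pi_w(y;\bar q)=\pi(y;d_U,d_V)$, where $U$ and $V$ consist of the entries of $\bar q$ in the $\alpha$-positions and in the $\beta$-positions respectively. Call $w$ \emph{good} if $\bigcup_{s<\omega}\pi_w(y;\bar q^s)$ is consistent whenever $\bar q^0<\bar q^1<\cdots$. By $L^*$-indiscernibility, it is enough to check one such sequence.

\medskip\noindent\emph{Claim 2.} If every $\alpha$ in $w$ precedes every $\beta$, then $w$ is good.

\smallskip
Otherwise there are an $L$-formula $\theta(y,z)$ and a tuple of Skolem terms $\tau$ such that $\pi_w(y;\bar q)$ implies $\theta(y,\tau(d_{\bar q}))$ for all $\bar q$, and $\{\theta(y,\tau(d_{\bar q^s}))\}_{s<\omega}$ is inconsistent. By indiscernibility this set is $k'$-inconsistent for some $k'$. For any $\chi\colon N\to\omega$, Claim 1 gives a copy $(b_l)_{l<N}$ such that $\theta(b_l,\tau(d_{\bar q^{\chi(l)}}))$ holds for all $l$. Move this copy to $(a_l)_{l<N}$ by an automorphism of $\C$. By Observation \ref{obs:colour}, $\theta$ has \TP{}, a contradiction.

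\medskip\noindent\emph{Claim 3.} If $w=w_1\alpha\beta w_2$ is good, then so is $w'=w_1\beta\alpha w_2$.

\smallskip
Let $h,h+1$ be the two displayed positions, and fix $N$. Choose intervals $J_0<J_1<\cdots$ of $\R$. In each $J_s$ choose increasing tuples $\bar q^{s,t}$ ($t<\omega$) which agree outside the positions $h,h+1$ and satisfy $q^{s,t}_{h+1}<q^{s,t+1}_h$. For $i,t<\omega$ put
\[
\Pi_{i,t}(y)=\bigcup_{iN\le s<(i+1)N}\pi_w(y;\bar q^{s,t}).
\]
Since $w$ is good, $\bigcup_i\Pi_{i,f(i)}$ is consistent for every $f\colon\omega\to\omega$.

The parameters of each row $(\Pi_{i,t})_{t<\omega}$ form an indiscernible sequence, and all these sequences have the same type. If $\bigcup_t\Pi_{0,t}$ were inconsistent, then one formula would be $k'$-inconsistent along every row, for one $k'$, and it would have \TP{}. So $\Pi_{0,0}\cup\Pi_{0,1}$ is consistent.

For $s<N$, let $\bar r^s$ be $\bar q^{s,0}$ with the entries in positions $h,h+1$ replaced by $q^{s,0}_{h+1}<q^{s,1}_h$. The $\alpha$-entries of $\bar r^s$ for $w'$ are those of $\bar q^{s,1}$ for $w$, and its $\beta$-entries for $w'$ are those of $\bar q^{s,0}$ for $w$. Hence $\Pi_{0,0}\cup\Pi_{0,1}$ implies $\pi_{w'}(y;\bar r^s)$ for all $s<N$. As $N$ was arbitrary, $w'$ is good.

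\medskip
By Claims 2 and 3, every word is good. By compactness there is $b$ such that $\varphi(d_c,b)$ holds for all irrational $c$, while $\varphi(x,b)$ $k$-divides over $\Sk(d_\Q)$. This contradicts Lemma \ref{lem:main} for $L^*$, which applies by Proposition \ref{prop:skolem}.
\end{proof}

Applying the main lemma a second time, now for $L$, we obtain the statement we need.

\begin{cor}\label{cor:dense}
($T$ \NTP{}) If $(a_i)_{i\in\R}$ is indiscernible and $\psi(z,b)$ divides over $a_\Q$, then $\psi(a_c,b)$ holds for only finitely many irrational $c$.
\end{cor}

\section{Uniform local character}\label{sec:ulc}

Say that $\varphi(x,B)$ has the \emph{$(p,q)$-property} if every sequence of $p$ elements of $B$, repetitions allowed, has a subsequence $b_1,\dots,b_q$ such that $\bigwedge_i\varphi(x,b_i)$ is consistent. A consistent set has the $(q,q)$-property for every $q$.

For a finite set of formulas $\Gamma$, a finite sequence is \emph{$\Gamma$-indiscernible} if any two increasing subtuples of the same length agree on the formulas of $\Gamma$.

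\begin{thm}\label{thm:main}
($T$ \NTP{}) For every $\varphi(x,y)$ and $k$ there are $q$, $\Delta$ and $N$ such that for every $p\ge q$ there is $d$ with the following property. If $B$ is finite and $\varphi(x,B)$ has the $(p,q)$-property, then there is $B_0\subseteq B$ with $|B_0|\le d$ such that no $\varphi(x,b)$ with $b\in B$ $(k,\Delta,N)$-divides over $B_0$.

In particular, $T$ has ULCFS.
\end{thm}

\begin{proof}
\emph{Step 1: two applications of compactness.}
By Proposition \ref{prop:res}, the following conditions on $(y_i)_{i\in\Z}$ are contradictory: the sequence is indiscernible, $\{\varphi(x,y_i)\}_i$ is consistent, and $\varphi(x,y_0)$ $k$-divides over $y_{\neq0}$. All three are type-definable. So there are $\ell\ge1$, $N_1$ and finite sets $\Gamma_1,\Delta_1$ for which the following holds. Let $z$ be a $2\ell$-tuple of $y$-tuples, and let $G(z,y)$ be the formula saying that $\varphi(x,y)$ does not $(k,\Delta_1,N_1)$-divide over $z$. Then:
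\begin{itemize}
\item[(a)] If $(b_{-\ell},\dots,b_\ell)$ is $\Gamma_1$-indiscernible and $\bigwedge_i\varphi(x,b_i)$ is consistent, then $G(b_{\neq0},b_0)$ holds.
\end{itemize}
Put $q=2\ell+1$.

Next, if $\varphi(x,b)$ $k$-divides over a set $C$, then $G(z,b)$ divides over $C$. Indeed, let $(b_j)_{j<\omega}$ be a $C$-indiscernible sequence witnessing the former. For any $c$, infinitely many $b_j$ have the same $\Delta_1$-type over $c$, and $G(c,b_j)$ fails for these $j$. So $\{G(z,b_j)\}_j$ is inconsistent.

By Corollary \ref{cor:dense}, the following conditions on $y$ and $(z_i)_{i\in\R}$ are therefore contradictory: the sequence is indiscernible, $G(z_i,y)$ holds for all irrational $i$, and $\varphi(x,y)$ $k$-divides over $z_\Q$. A finite part of these conditions is already contradictory. After adding indices, we may assume that the indices it mentions are alternately irrational and rational. So there are $h\ge1$, $N$ and finite sets $\Gamma_2,\Delta$ such that:
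\begin{itemize}
\item[(b)] If $(u_1,v_1,\dots,u_h,v_h)$ is a $\Gamma_2$-indiscernible sequence of $z$-tuples and $G(u_i,b)$ holds for all $i$, then $\varphi(x,b)$ does not $(k,\Delta,N)$-divide over $\bar v=(v_1,\dots,v_h)$.
\end{itemize}

Fix $p\ge q$. By Ramsey's theorem, choose $R_1$ such that every sequence of $R_1$ $y$-tuples has a $\Gamma_1$-indiscernible subsequence of length $p$. Choose $R_2$ such that every sequence of $R_2$ $z$-tuples has a $\Gamma_2$-indiscernible subsequence of length $2h$. Put
\[
\delta_1=\binom{R_1}{q}^{-1},\qquad\delta_2=\binom{R_2}{2h}^{-1},\qquad d=\frac{2\ell h}{\delta_1^h\,\delta_2}.
\]
Let $B$ be finite and non-empty, with the $(p,q)$-property, and put $Z=B^{2\ell}$.

\medskip\noindent\emph{Step 2: a random base.}
We claim that there is a probability measure $\mu$ on $Z$ such that
\begin{equation}\label{eq:mu}
\mu\{c\in Z\mid G(c,b)\}\ge\delta_1\qquad\text{for every }b\in B.
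\end{equation}
Let $\nu$ be any probability measure on $B$, and draw $R_1$ elements independently according to $\nu$. They have a $\Gamma_1$-indiscernible subsequence of length $p$. By the $(p,q)$-property, this has a subsequence of length $q$ to which (a) applies.

Each of the $\binom{R_1}{q}$ subsequences of length $q$ has distribution $\nu^q$. So the set of $(b_{-\ell},\dots,b_\ell)$ satisfying $G(b_{\neq0},b_0)$ has $\nu^q$-measure at least $\delta_1$. By averaging, some $c\in Z$ has $\nu\{b\mid G(c,b)\}\ge\delta_1$. Since $\nu$ was arbitrary, the minimax theorem for finite matrix games gives \eqref{eq:mu}.

\medskip\noindent\emph{Step 3: selection.}
For $\bar u,\bar v\in Z^h$, say that $\bar v$ \emph{captures} $\bar u$ if, for every $b\in B$ satisfying $\bigwedge_iG(u_i,b)$, the formula $\varphi(x,b)$ does not $(k,\Delta,N)$-divide over $\bar v$. We claim that for every probability measure $\lambda$ on $Z$, some $\bar v$ captures a set of $\lambda^h$-measure at least $\delta_2$.

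Draw $R_2$ elements independently according to $\lambda$. Some subsequence $(u_1,v_1,\dots,u_h,v_h)$ is $\Gamma_2$-indiscernible, and then $\bar v$ captures $\bar u$ by (b). As in Step 2, the set of pairs $(\bar u,\bar v)$ such that $\bar v$ captures $\bar u$ has $\lambda^{2h}$-measure at least $\delta_2$. The claim follows by averaging.

\medskip\noindent\emph{Step 4: the greedy construction.}
We choose $\bar v^1,\bar v^2,\dots\in Z^h$ successively. Suppose that there is $b\in B$ such that $\varphi(x,b)$ $(k,\Delta,N)$-divides over each of the tuples chosen so far. Put $Y=\{c\in Z\mid G(c,b)\}$. No member of $Y^h$ has been captured yet, and $\mu(Y)\ge\delta_1$ by \eqref{eq:mu}.

Apply Step 3 to $\mu$ conditioned on $Y$. We get a tuple which captures a subset of $Y^h$ of $\mu^h$-measure at least $\delta_1^h\delta_2$, and we choose it next.

At each step the measure of the captured part of $Z^h$ grows by at least $\delta_1^h\delta_2$. So the construction stops after at most $(\delta_1^h\delta_2)^{-1}$ steps. Let $B_0$ consist of the elements of $B$ occurring in the chosen tuples, so that $|B_0|\le d$. For every $b\in B$ there is a chosen tuple over which $\varphi(x,b)$ does not $(k,\Delta,N)$-divide. Hence it does not $(k,\Delta,N)$-divide over $B_0$.
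\end{proof}

\begin{proof}[Proof of the equivalence of (1), (2) and (3) in Theorem \ref{thm:intro}]
We have just shown that (1) implies (3), and (3) clearly implies (2). Suppose that $\varphi$ has \TP{}, witnessed by $k$ and an array with mutually indiscernible rows. Let $B$ consist of $d+1$ entries of the first column. Then $\varphi(x,B)$ is consistent, and each of its members $k$-divides over the others. So (2) fails.
\end{proof}

\begin{rem}
Suppose that there is $k$ such that every instance of $\varphi$ which divides over a set $k$-divides over it. This holds, for example, for every formula in a dependent theory. Then Theorem \ref{thm:main} gives $B_0$ of bounded size over which no member of $\varphi(x,B)$ divides at all.
\end{rem}

Because ULCFS is a first order statement, it passes to ultraproducts.

\begin{cor}\label{cor:pseudo}
($T$ \NTP{}) Let $M=\prod_iM_i/\mathcal U$ be an ultraproduct of models of $T$, and let $B=\prod_iB_i/\mathcal U$ with each $B_i\subseteq M_i$ finite. Then for every finite tuple $a$ from $M$ there is $B_0\subseteq B$ with $|B_0|\le|T|$ such that $a\ind^d_{B_0}B$.
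\end{cor}

\begin{proof}
Let $(a_i)$ represent $a$. Given $\varphi(x,y)$ and $k$, apply ULCFS to the set of $y$-tuples $b$ from $B_i$ satisfying $\varphi(a_i,b)$. By \L o\'s's theorem there is a finite $B_{\varphi,k}\subseteq B$ over which no instance of $\varphi$ in $\tp(a/B)$ $(k,\Delta,N)$-divides. Let $B_0$ be the union of the sets $B_{\varphi,k}$.
\end{proof}

\section{Quantitative results}\label{sec:quant}

We complete the proof of Theorem \ref{thm:intro}.

\begin{thm}\label{thm:count}
$T$ is \NTP{} if and only if for every $\varphi(x,y)$ and $m$ there is $D$ such that for every $r$ there is $C_r$ with
\[
f_\varphi(m,r,l)\le C_r\,l^D\qquad\text{for all }l\ge1.
\]
\end{thm}

\begin{proof}
Assume that $T$ is \NTP{}. Let $\psi(x,\bar y)=\bigwedge_{i<2m}\varphi(x,y_i)$. Take $d\ge1$, $\Delta$ and $N\ge2$ from ULCFS for $\psi$ and $k=2$, and put $D=2md$.

Let $\mathcal S$ be a family of subsets of a set $B$ of size $l$, as in Definition \ref{def:count}. We may assume that its members are non-empty. For $S\in\mathcal S$, the set $\psi(x,S^{2m})$ is consistent. So there is $c(S)\in B^D$ over which no member of $\psi(x,S^{2m})$ $(2,\Delta,N)$-divides. It suffices to bound, independently of $l$, the number of $S\in\mathcal S$ for which $c(S)$ has a given value $c$.

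Let $S_0,\dots,S_{n-1}$ be distinct such sets. Enumerate $S_s$ as $(b^s_i)_{i<r}$, with repetitions if necessary. For $s<s'$ there are $m$-tuples $I,J$ of indices such that the instances of $\varphi$ given by $b^s_I$ and $b^{s'}_J$ are jointly inconsistent. Colour the pair $\{s,s'\}$ by one such $(I,J)$. Colour each single $s$ by the list of the $\Delta$-types over $c$ of all the tuples $b^s_Ib^s_J$. The number of colours is bounded in terms of $r$, $m$, $\Delta$ and $D$.

If $n$ exceeds the corresponding Ramsey number, then there is a set of $N$ indices which is homogeneous for both colourings, say with colour $(I,J)$ on pairs. For $s$ in this set, the formulas $\psi(x,b^s_Ib^s_J)$ are pairwise inconsistent, and their parameters have the same $\Delta$-type over $c$. So each of them $(2,\Delta,N)$-divides over $c$, contrary to the choice of $c$.

Conversely, suppose that some formula has \TP{}. We recall the standard reduction to $k=2$. Choose $\varphi$ and an array $(b_{i,j})$ with $k$ as small as possible, with mutually indiscernible rows which form an indiscernible sequence. Suppose that $k>2$. If $\{\varphi(x,b_{i,0})\wedge\varphi(x,b_{i,1})\}_i$ is consistent, then grouping the columns in pairs gives \TP{} with $\lceil k/2\rceil<k$. Otherwise its first $n$ members are inconsistent for some $n$, and grouping the rows in blocks of $n$ gives \TP{} with $2$-inconsistent rows. Both cases contradict minimality, so $k=2$.

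The $n^r$ paths through an $r\times n$ subarray are now consistent and pairwise $1$-inconsistent. Hence $f_\varphi(1,r,rn)\ge n^r$ for all $r$ and $n$, and no exponent $D$ works for all $r$.
\end{proof}

\section{Problems}\label{sec:problems}

\begin{problem}
Our bounds come from compactness and Ramsey's theorem. Suppose that $x=x$ has finite burden. Can the exponent $D$ in Theorem \ref{thm:count} be bounded in terms of that burden and $m$?
\end{problem}

\begin{problem}
The random graph shows that $C_r$ must sometimes grow exponentially in $r$. Is exponential growth always enough?
\end{problem}

\begin{problem}
The proof of Theorem \ref{thm:main} uses \NTP{} for formulas built from $\varphi$ with quantifiers and with the variables exchanged. Does the conclusion hold in an arbitrary theory if no Boolean combination of instances of $\varphi(x,y)$ has \TP{} in the variable $x$?
\end{problem}

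\end{document}
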